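# Consensus in zero-temperature Ising dynamics with biased ties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider majority dynamics on $\mathbb Z^d$ started from independent spins with plus density $p$, in which ties are resolved to plus with probability $q$. For every $d\ge2$ and $q<1$, we prove that all spins fixate to minus when $p$ is small. This answers a question of Damron, Petrov and Sivakoff. On $\mathbb Z^2$ we prove that every biased rule reaches consensus from every initial density, including the critical one. At $p=1/2$, an arbitrarily small bias decides the outcome.

## 1. Introduction

Each site of $\mathbb Z^d$, $d\ge2$, carries a spin $\pm$ and an independent rate-one Poisson clock. When its clock rings, a site adopts the majority spin of its $2d$ neighbours. In a tie it becomes plus with probability $q$. The initial spins are independent, each plus with probability $p$.

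Say that *plus wins* if almost surely every site is eventually plus, and similarly for minus. Put
$$q_c(p,d)=\inf\{q:\text{ plus wins}\}.$$

**Previous results.** For $q=1/2$, Nanda, Newman and Stein [10] proved that every site of $\mathbb Z^2$ flips infinitely often when $p=1/2$. Fontes, Schonmann and Sidoravicius [5] proved that plus wins when $p$ is near $1$. Morris [9] showed that the threshold tends to $1/2$ as $d\to\infty$.

For biased ties, Lacoin [8] studied the shape of a single shrinking droplet. The strongest consensus result I know is that of Damron, Petrov and Sivakoff [3], who proved $q_c(p,d)<1$ for all $p\in(0,1)$. Their paper leaves two problems open.

1. Their Question 1: is $1/2<q_c(p,d)<1$ for some $p$ and some $d\ge2$?
2. Is $q_c(1/2,d)=1/2$ for some $d\ge2$?

We answer both.

**Theorem 1.** For every $d\ge2$ and $q<1$ there is $p_0>0$ such that minus wins for all $p\le p_0$.

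Hence $q_c(p,d)\to1$ as $p\downarrow0$. Together with [3], this gives $1/2<q_c(p,d)<1$ for all small $p>0$, in every dimension $d\ge2$.

**Theorem 2.** Let $d=2$ and $1/2<q<1$. There is $p_c(q)\in(0,1/2)$ such that plus wins if $p>p_c(q)$ and minus wins if $p\le p_c(q)$.

Exchanging the spins gives the corresponding statement for $0<q<1/2$. In particular, $q_c(1/2,2)=1/2$. Theorem 2 is proved only in the plane, and the unbiased conjecture that plus wins for $q=1/2$ and all $p>1/2$ is not addressed.

**Method.** Damron, Kogan, Newman and Sidoravicius [2] prove fixation in a slab in two steps. First, since each site has finitely many energy-lowering flips, any pattern from which such a flip can be forced must eventually disappear. Second, once these patterns are gone, fixed regions spread to their neighbours.

The lattice $\mathbb Z^2$ has no finite fixed regions, but a bias makes plus rectangles exponentially long-lived. We use these as a substitute and let the size of the excluded patterns grow with time (Sections 6 and 7).

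We also use the rectangle merging of Aizenman and Lebowitz [1], a multiscale scheme in the spirit of [5], Straley's growing-square argument [4], and Gärtner's exponential transform [6].

## 2. Standard facts

Identify a configuration with its set $\sigma$ of plus sites. A flip is *legal* if at least $d$ neighbours disagree with the site, and *energy-lowering* if more than $d$ do. Write $\Lambda_r(x)=x+[-r,r]^d$ and $\Lambda_r=\Lambda_r(0)$. Distances are $\ell^1$ distances, and side lengths count sites.

**Monotonicity.** With common clocks and coins, the process is increasing in the initial state and in $q$. Freezing sites at minus decreases it.

**Association.** Under the product initial law, increasing events of $\sigma_t$ are positively correlated, by Harris's theorem [7].

**Finite speed.** A *ringing path* is a self-avoiding path whose clocks ring in order. A ringing path of $D$ sites with a given endpoint occurs in a given time interval of length $t$ with probability at most
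$$(2de\,t/D)^D.\tag{1}$$
Differences between coupled processes spread only along ringing paths.

For the next two facts, let $d=2$ and $1/2<q<1$.

**Forcing.** Fix a sequence of $j$ legal flips in a finite set $U$. With probability at least
$$e^{-5|U|}\big((1-q)/j\big)^j,\tag{2}$$
these flips occur in order during the next unit of time, and no other ring occurs in or next to $U$. For $j=0$, the second factor is $1$.

**Energy** [10]. Let $\mathcal E(t)$ be the probability that two given neighbours disagree at time $t$. There are two edges per site. No flip increases the number of disagreeing edges, and an energy-lowering flip decreases it by at least two. By translation invariance, $\mathcal E$ is nonincreasing and
$$\mathbb E\,\#\{\text{energy-lowering flips at }0\text{ after time }t\}\le\mathcal E(t).\tag{3}$$

## 3. Proof of Theorem 1

We cover the plus set by boxes and update the cover in stages.

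### Isolated boxes

Suppose some boxes are at mutual distance at least $3$. A site outside them has at most one neighbour in their union. The process started from this union therefore stays inside it, and the boxes evolve independently.

Consider one such box, with shortest side $b$, say in direction $e_1$. Order its lines in direction $e_1$ lexicographically. If an initial segment of these lines is entirely minus, it stays so, because each of its sites has at most $d-1$ plus neighbours.

To clear the next line, require that during the $i$th unit of time, $1\le i\le b$, its $i$th site rings exactly once with a minus coin, and its $(i-1)$st site does not ring. The $i$th site then becomes minus and the earlier sites stay minus. Thus an attempt lasting time $b$ clears the line with probability at least
$$e^{-Hb},\qquad H=2-\log(1-q).\tag{4}$$

### The induction hypothesis

The *size* $\phi(R)$ of a box is the sum of its side lengths. For a translation-invariant function $\mu\ge0$ on boxes, set
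$$\|\mu\|_A=\sum_{R\text{ up to translation}}\mu(R)e^{A\phi(R)}.$$
A random finite family of boxes, with repetitions allowed, is *$\mu$-dominated* if, for all $R_1,\dots,R_r$, the expected number of $r$-tuples of distinct members equal to $(R_1,\dots,R_r)$ is at most $\prod_i\mu(R_i)$.

Put
$$A_0=24H+1,\qquad W=(5e^{A_0})^d,\qquad\delta=1/(4W),$$
and take $j_0=j_0(d,q)$ large. Stages are indexed by $j=j_0,2j_0,4j_0,\dots$, and stage $j$ lasts time $t=e^{8Hj}$. The parameter $A$ starts at $A_0$ and decreases to $A'=A-j^{-1/2}$ after stage $j$. Thus always $A\ge24H$.

For now, delete all initial pluses outside $\Lambda_L$. All bounds will be uniform in $L$. We prove the following by induction.

> At the start of stage $j$, the plus set is covered by a $\mu$-dominated family determined by the past. Here $\mu$ is supported on boxes with all sides at least $j$, and $\|\mu\|_A\le\delta$.

Initially, put a cube of side $j_0$ at each plus site. The hypothesis holds if $pe^{dA_0j_0}\le\delta$, which defines $p_0$.

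### Merging

Call a box *small* if its size is less than $t^3$, and *large* otherwise. As long as two small members are at distance at most $2$, replace them by their bounding box.

Every resulting member is the root of a binary tree of mergers, and distinct members have disjoint sets of leaves. So the merged family is dominated by the increasing limit $\bar\mu$ of
$$\mu_0=\mu,\qquad\mu_{h+1}(R)=\mu(R)+\sum_{(R_1,R_2)\text{ merging to }R}\mu_h(R_1)\mu_h(R_2).$$

In a merger,
$$\phi(R)=\phi(R_1)+\phi(R_2)-\sum_{i=1}^d o_i,$$
where $o_i\ge-1$ is the overlap of the two projections on axis $i$, a gap counting negatively.

Fix the two shapes. If neither projection contains the other, each value of $o_i$ arises from at most two relative offsets. If one contains the other, there are at most $t^3$ offsets, and $o_i\ge j$. The sum of $e^{-Ao_i}$ over offsets is therefore at most
$$2\sum_{o\ge-1}e^{-Ao}+t^3e^{-Aj}\le5e^{A_0}.$$
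It follows that $\|\mu_{h+1}\|_A\le\delta+W\|\mu_h\|_A^2$, and hence $\|\bar\mu\|_A\le2\delta$.

### Running the stage

Compare the true process with the process started from the union of the small members, which evolve independently.

Put $D=\lceil t^2\rceil$ and tile space by cubes of side $D$. Call a tile *bad* if it meets $\Lambda_L$ and a ringing path of $D$ sites ends in it during the stage. By (1), this has probability at most
$$\beta=D^d(2de/t)^D.$$
Tiles whose indices agree modulo $3$ are independent. So $r$ given tiles are all bad with probability at most $\beta^{r/3^d}$.

Throughout the stage, every true plus site is plus in the comparison process, or lies within distance $D$ of a large member, or lies in a bad tile. In particular, for $j_0$ large,
$$\mathbb P(0\text{ is plus at some time in stage }j)\le2\delta\sup_{s\ge2j}(2s)^de^{-As}+\beta\le e^{-j}.\tag{5}$$

The following boxes cover the plus set at the end of the stage, and have all sides at least $2j$:

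1. Each large member, enlarged by $D$ in every direction.
2. Each small member of size at least $j^2$, with every side lengthened by $j$.
3. Each member of size less than $j^2$ whose sides are all at least $2j$.
4. Each remaining member whose comparison process has survived, with every side lengthened by $j$.
5. Each bad tile.

By (4), a candidate for class 4 survives with probability at most
$$\pi=j^{2d}\exp\Big(-\Big\lfloor\frac{t}{2j^{2d+1}}\Big\rfloor t^{-1/4}\Big)\le e^{-2dA_0j}.$$
Given the past, the probability that $r_1$ given candidates survive and $r_2$ given tiles are bad is at most
$$\min\{\pi^{r_1},\beta^{r_2/3^d}\}\le\pi^{r_1/2}\beta^{r_2/(2\cdot3^d)}.$$
So the new family is $\mu'$-dominated, where $\mu'$ is obtained by transporting $\bar\mu$ through the enlargements, multiplying by $\sqrt\pi$ in class 4, and adding weight $\beta^{1/(2\cdot3^d)}$ on cubes of side $D$.

In classes 1–3, a size $s\ge2j$ becomes at most $s(1+d/j)$. For large $j$,
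$$A's(1+d/j)\le As-\sqrt j.$$
In class 4, $\sqrt\pi\,e^{A'(s+dj)}\le e^{As-\sqrt j}$. Therefore
$$\|\mu'\|_{A'}\le2\delta e^{-\sqrt j}+\beta^{1/(2\cdot3^d)}e^{dA_0D}\le\delta$$
if $j_0$ is large. This completes the induction.

By finite speed, (5) remains true as $L\to\infty$. Borel–Cantelli and translation invariance prove Theorem 1. ∎

## 4. Long-lived rectangles

From now on $d=2$ and $1/2<q<1$. Constants $c,C$ may depend on $q$. Put
$$\theta=\sqrt{q/(1-q)}>1,\qquad\gamma=1-2\sqrt{q(1-q)}>0.$$

The *corner process* is the dynamics on $\{1,2,\dots\}^2$, with the exterior frozen at minus, when the minus set in the quadrant is a finite Young diagram $Y$. Addable cells are added at rate $1-q$, and removable cells are removed at rate $q$. Define
$$\Psi(Y)=\sum_{(i,j)\in Y}\theta^{i+j-2},\qquad h(u)=|u|+2\,\#\{(i,j)\in Y:i-j=u\}.$$

Write $\mathcal L$ for the generator. Checking local minima, local maxima and slopes of $h$ gives Gärtner's identity
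$$\mathcal L\theta^{h(u)}=\sqrt{q(1-q)}\,\big(\theta^{h(u-1)}+\theta^{h(u+1)}\big)-\theta^{h(u)}.$$
Since $(\theta^2-1)\Psi=\sum_u(\theta^{h(u)}-\theta^{|u|})$, summing gives $\mathcal L\Psi=-\gamma\Psi+1-q$. Hence
$$\mathbb E\Psi(Y_t)\le e^{-\gamma t}\Psi(Y_0)+\frac1\gamma,\qquad\mathbb P\Big(\sup_{s\le t}\Psi(Y_s)\ge v\Big)\le\frac{\Psi(Y_0)+t}{v}.\tag{6}$$
The corner process is reversible for the weights $\theta^{-2|Y|}$. Started from the empty diagram, it therefore satisfies
$$\mathbb P(Y_t=Y)\le\theta^{-2|Y|}.\tag{7}$$

For a rectangle $R$, let $R^{(m)}$ be the set of its sites at distance at least $m$ from all four corners. The next two lemmas also hold when sites outside $R$ are frozen.

**Lemma 3 (stability).** Suppose both sides of $R$ are at least $4m$, and $\sigma_0\supset R^{(j)}$ with $0\le j\le m$. Then $R^{(m)}$ stays plus throughout $[0,t]$ with probability at least $1-4(j^2\theta^j+t)\theta^{-m}$.

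*Proof.* By monotonicity, start from $R^{(j)}$ with minus exterior. Until a site of $R^{(m)}$ flips, the four corners evolve as separate corner processes. Such a flip makes one of their $\Psi$-values at least $\theta^m$. Apply (6). ∎

A *cross* of $R$ is the union of a row and a column of $R$.

**Lemma 4 (filling).** There are $c_1>0$ and $C_1\ge1$ with the following property. Fix a rectangle $R$ with sides at most $N$, a cross of $R$, and $t\ge C_1N$. There is an event of probability at least $c_1$, determined by the clocks and coins in $R$ during $[0,t]$, on which the following holds: if the cross stays plus throughout $[0,t]$, then $\sigma_t\supset R$.

*Proof.* Freeze the cross at plus and the exterior of $R$ at minus, and start all other sites at minus. Take the event that this process fills $R$ at time $t$. The stated implication follows by monotonicity.

The complement of the cross consists of at most four rectangles, which evolve independently. In each, the minus set is contained in a corner process with $\Psi(Y_0)\le N^2\theta^{2N}$. For $C_1$ large, (6) gives $\mathbb P(|Y_{t-1}|\le4/\gamma)\ge1/2$. By forcing, the remaining cells then disappear during the last unit of time with probability bounded below. ∎

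**Lemma 5.** There is an integer $K$ such that the following holds for all large $\ell$. Start from a configuration containing
$$X_\ell=\big([-K\ell,K\ell]\times\{0,1\}\big)\cup\big(\{0,1\}\times[-K\ell,K\ell]\big).$$
Even with the exterior of $\Lambda_{K\ell}$ frozen at minus, the origin stays plus until time $\theta^{\ell/2}$ with probability at least $c_1/2$.

*Proof.* Take $R=\Lambda_{2\ell}$, $t=5C_1\ell$ and $K=\lceil40eC_1\rceil+2$. Away from its ends, a site of either strip has three neighbours in that strip. It can turn minus only after one of them has.

By (1), the central cross of $R$ therefore stays plus until time $t$ with probability $1-o(1)$. By Lemma 4, with probability at least $c_1-o(1)$ we also have $\sigma_t\supset R$. Now apply Lemma 3 with $j=0$ and $m=\ell$. ∎

## 5. A criterion for plus to win

An *$n$-run* is a set of $n$ consecutive plus sites in a row or column. Let $r_n(t)$ be the probability that $n$ given consecutive sites are plus at time $t$. Put
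$$a=\frac{\log\theta}{1000K}.$$

**Proposition 6.** If $r_{n_1}(t_0)>e^{-an_1}$ for some $n_1\ge1$ and $t_0\ge0$, then plus wins.

*Proof.* For large $n$, put $\ell=\lceil10\log n/\log\theta\rceil$. Consider the multiples $j$ of $\lceil n^{1/4}\rceil$ with $|j|\le n/2$, and set
$$Z(n,j)=\{(\pm(n+1),j),\ (j,\pm(n+1))\}.$$
Call $j$ *good for $n$* if $\sigma_{t_0}\supset z+X_\ell$ for all $z\in Z(n,j)$. This requires sixteen runs of length $2K\ell+1$. By association, its probability is at least
$$e^{-16a(2K\ell+1+n_1)}\ge n^{-1/2}$$
for large $n$.

For fixed $n$, the boxes of radius $n^{1/4}/3$ around all these sites $z$ are disjoint. Run the dynamics separately in each box until time $t_0$. By (1), this changes the spins on the sets $z+X_\ell$ with total probability at most $e^{-n^{1/4}}$ for large $n$. A binomial tail bound now shows that at least $n^{1/5}$ values of $j$ are good, except with probability summable in $n$.

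By association, for every large $n_0$ the following event has positive probability: $\sigma_{t_0}\supset\Lambda_{n_0}$, and each $n\ge n_0$ has at least $n^{1/5}$ good values. Condition on such a configuration and reset time to zero.

Apply Lemma 5 in disjoint boxes. Except with probability $(1-(c_1/2)^4)^{n^{1/5}}$, some $Z(n,j)$ stays plus until time $n^5$.

Set $\tau_{n_0}=0$, and let $\tau_{n+1}$ be the first time at or after $\tau_n+1$ when $\Lambda_{n+1}$ is plus. Suppose $\tau_n\le n^4$. By Lemma 3, $\Lambda_n^{(\lfloor n/2\rfloor)}$ stays plus during $[\tau_n,\tau_n+n^3]$, except with probability $4n^3\theta^{-\lfloor n/2\rfloor}$.

Together with $Z(n,j)$, this set contains a cross of $\Lambda_{n+1}$. Apply Lemma 4 on $n$ consecutive intervals of length $C_1(2n+3)$, and take a union bound over $j$. Outside a further event of probability $(n+1)(1-c_1)^n$, we obtain
$$\tau_{n+1}\le\tau_n+n^3\le(n+1)^4.$$

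These failure probabilities are summable. For $n_0$ large, with positive probability no failure occurs. Then $\Lambda_{n/2}$ is plus throughout $[\tau_n,\tau_{n+1}]$ for every $n\ge n_0$, and $\tau_n\to\infty$. So all sites are eventually plus.

This last event is a translation-invariant function of i.i.d. data, so it has probability one. ∎

## 6. Decay when the criterion fails

In this section and the next, assume
$$r_n(t)\le e^{-an}\quad\text{for all }n\ge1,\ t\ge0.\tag{8}$$

A site $z$ is *$k$-fragile* if some sequence of at most $k+2$ legal flips in $\Lambda_{k+2}(z)$ ends with an energy-lowering flip. For large $k$, forcing gives
$$z\text{ is }k\text{-fragile}\ \Longrightarrow\ \mathbb P\big(\text{an energy-lowering flip occurs in }\Lambda_{k+2}(z)\text{ within time }1\big)\ge e^{-k^2}.\tag{9}$$

We use three further geometric terms.

- A *bend* at $z$ is a pair of perpendicular neighbours that both disagree with $z$.
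- A *neck* is a plus site with exactly two minus neighbours, which are opposite each other.
- A *facet* is a sign $s=\pm1$ together with a maximal vertical interval $I$ of plus sites such that $I+se_1$ is entirely minus.

The top end $x$ of a facet is *convex* if $x+e_2$ is minus, and *concave* otherwise. In the concave case, maximality makes $x+se_1+e_2$ plus, so the minus site $x+se_1$ has a bend. Bottom ends are treated in the same way.

Convex ends correspond bijectively to bends at plus sites. Distinct concave ends give distinct bends at minus sites.

**Lemma 7.**

(i) If a facet has fewer than $k$ sites and two convex ends, its sites are $k$-fragile.

(ii) If a neck $z$ is not $k$-fragile, there is a facet with at least $k$ sites, one end of which is connected to $z$ by plus sites within $\Lambda_1(z)$.

*Proof.* For (i), flip the sites from top to bottom. Each flip is legal and the last lowers the energy.

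For (ii), put $z=(0,0)$ and consider its four diagonal sites. The two next to a minus neighbour of $z$ cannot both be plus, since that neighbour would have an energy-lowering flip. The two next to a plus neighbour cannot both be minus, since that neighbour would have such a flip after $z$ flips. So, up to reflection, $\pm(1,1)$ are plus and $\pm(1,-1)$ are minus.

*Case 1: the plus neighbours of $z$ are $(0,\pm1)$.* There is a facet $\{0\}\times[0,j]$ with $s=-1$ and $j\ge1$. Suppose it has fewer than $k$ sites. If its top is convex, flip $(0,0),\dots,(0,j)$ to minus. If its top is concave, flip $(-1,0),\dots,(-1,j)$ to plus.

*Case 2: the plus neighbours are $(\pm1,0)$.* There is a facet $\{1\}\times[1,j]$ with $s=-1$. Suppose it has fewer than $k$ sites. If its top is convex, flip $(0,0),(1,0),\dots,(1,j)$ to minus. If its top is concave, flip $(0,1),\dots,(0,j)$ to plus.

Each of these sequences is legal and ends with an energy-lowering flip, contradicting the assumption on $z$. ∎

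Let $\rho(t)=\mathbb P(0\in\sigma_t)$.

**Proposition 8.** Under (8), $\mathcal E(t)+\rho(t)\le\exp(-(\log t)^{1/3})$ for all large $t$.

*Proof.* By (8), facets are almost surely finite. Let $f(t)$ be their mean number per site, and let $\eta(t)$ be the probability that $0$ is $k$-fragile.

The mean total length of facets per site is $\mathcal E(t)$. So facets with at least $k$ sites have density at most $\mathcal E/k$. By Lemma 7, both necks and facets with two convex ends have density at most $C(\mathcal E/k+\eta)$. Every other facet has at least one concave end and at most one convex end.

A non-fragile site has at most one bend. If it is minus and has a bend, it flips at rate $q$. If it is plus, it can flip only when it has a bend or is a neck, and then its rate is $1-q$. Therefore
$$\rho'\ge(2q-1)f-C(\mathcal E/k+\eta).\tag{10}$$

By (3) and (9), $\int_T^{2T}\eta\,dt\le(2k+5)^2e^{k^2}$. Also $\int_T^{2T}\rho'\,dt\le1$. So for large $k$ there is $t\in[T,2T]$ with
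$$f(t)\le C_2\mathcal E(t)/k+e^{2k^2}/T,$$
where $C_2\ge1$ is a constant.

Put $\ell=\lfloor k/(4C_2)\rfloor$. Every site of a facet longer than $2\ell$ starts an $\ell$-run upwards or downwards. Hence
$$\mathcal E(t)\le2\ell f(t)+4r_\ell(t)\le\tfrac12\mathcal E(t)+ke^{2k^2}/T+4e^{-a\ell}.$$
Taking $k=\lfloor(\log T)^{2/5}\rfloor$ gives
$$\mathcal E(2T)\le\mathcal E(t)\le\exp\big(-c(\log T)^{2/5}\big).$$
Finally, use $\rho(t)\le r_n(t)+n\mathcal E(t)$ with $n=\lceil\log t\rceil$. ∎

## 7. From decay to fixation

Proposition 8 still allows rare visits of plus to the origin. We show that such a visit cannot be too likely to end without producing a fragile site or a long run.

For large $n$, put
$$m=\lceil(\log n)^2\rceil,\qquad k=8m^4,\qquad B=\Lambda_{2n^2}.$$
In this section, fragile means $k$-fragile. Let $\zeta$ be the first time that $B$ contains a fragile site or an $n$-run. Define the *quiet exit* event
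$$Q=\{\sigma_t\cap B=\varnothing\text{ for some }t<\zeta\}.$$
The next two lemmas concern arbitrary deterministic initial states and do not use (8).

### 7.1 A thick rectangle spreads or loses energy

**Lemma 9.** For large $n$, if $\sigma_0$ contains a $k\times k$ square inside $\Lambda_{n^2+3k}$, then $\mathbb P(Q)\le1/2$.

*Proof.* Consider rectangles $R$ that contain this square and have sides at most $n+1$. Define
$$g(R)=\sup_{\sigma\supset R}\mathbb P_\sigma(Q).$$
If a side is at least $n$, then $\zeta=0$ and $g(R)=0$. Otherwise, let $g'$ be the maximum of $g$ over the rectangles of this class that strictly contain $R$. We prove
$$g(R)\le g'+n^{-2}.\tag{11}$$
A strictly increasing chain of these rectangles has at most $2n$ steps, so (11) implies the lemma.

*Step 1: the first contact.* Start from any $\sigma\supset R$. Let $S$ be the first time there is a plus site at distance $1$ or $2$ from $R$. Before $S$, sites at distance $1$ have at most one plus neighbour and cannot flip.

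Consequently, $S$ is determined by the initial state and the clocks and coins outside $R$. Up to time $S$, the process in $R$ equals the process $\xi$ started from $R$ with minus exterior. In particular, $S$ and $\xi$ are independent.

*Step 2: the isolated rectangle.* Translating and rotating, write $R=[1,M]\times[1,M']$ with $k\le M'\le M<n$. Let $\nu$ be the first time that either

- a boundary row or column of $R$ has fewer than $k$ plus sites in $\xi$, or
- $|R\setminus\xi|\ge kM/2$.

Up to time $\nu$, the set $R\setminus\xi$ consists of four disjoint Young diagrams evolving as independent corner processes. To verify this inductively, we check that before $\nu$ the diagrams cannot interact.

The first condition keeps each diagram away from the far sides of $R$ and from the two adjacent diagrams. Suppose the southwest and northeast diagrams contain sites $(i,j)$ and $(i',j')$ at distance at most $2$. The right and left columns retain at least $k$ plus sites, so $j\ge k-1$ and $M'-j'+1\ge k-1$. Then
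$$|R\setminus\xi|\ge ij+(M-i'+1)(M'-j'+1)\ge(k-1)(M-1)\ge kM/2,$$
which is impossible before $\nu$. The other opposite pair is treated identically.

Using extra randomness, extend the four corner processes beyond $\nu$, independently of $S$. By (6), for every $j$,
$$\mathbb P\big(S<\nu,\ \sigma_S\not\supset R^{(j)}\big)\le4\gamma^{-1}\theta^{-j}.\tag{12}$$

From any state of $\xi$, the top row can be emptied in unit time with probability at least $e^{-CM\log M}$. With $u=e^{Mm}$, it follows that $\mathbb P(\nu>u)\le\theta^{-2k}$.

At most $4^M$ diagrams fit in an $M\times M$ square, and each has total jump rate at most $2M+1$. Integrating (7) over $[0,u+1]$ shows that the second condition triggers $\nu$ by time $u$ with probability at most
$$CM(u+1)4^M\theta^{-kM/4}\le\theta^{-2k}.$$
So the first condition triggers $\nu$, except with probability $2\theta^{-2k}$.

If it does and $\nu\le S$, a boundary line holds a maximal run of fewer than $k$ pluses whose exterior neighbours are minus. Flipping that run in order ends with an energy-lowering flip. Thus $\zeta\le\nu$. Since $R$ has contained a plus throughout, $Q$ fails.

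*Step 3: restoring $R$.* On $\{S<\nu\}$, let $S'$ be the first time at or after $S+n^3$ when $R$ is entirely plus.

Suppose $\sigma_S\supset R^{(k/8)}$. By Lemma 3, $R^{(k/4)}$ stays plus for a further time $2n^3$, except with probability $\theta^{-k/9}$. This set contains a central cross of $R$. Applying Lemma 4 on $n$ disjoint time intervals then gives $S'\le S+2n^3$, except with probability $(1-c_1)^n$.

Combine this with Step 2 and (12). Outside an event of probability $\varepsilon=\theta^{-k/10}$, the event $Q$ implies that $S<\nu$, that $S'<\infty$, and that the process restarted at $S'$ has a quiet exit.

*Step 4: a chance to grow.* Choose a site $z$ making the contact at time $S$, and let $R'$ be the bounding rectangle of $R\cup\{z\}$. We claim that, on $\{S<\nu,\ \sigma_S\supset R^{(m)}\}$,
$$\mathbb P\big(\sigma_{S+n^3}\supset R'\mid\mathcal F_S\big)\ge\alpha:=e^{-m^3}.\tag{13}$$

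Choose a square $R_1$ of side $6m$ with $z\in R_1\subset R'$. First refill the corners of $R$, working outwards. Next fill $R_1$ by legal flips. This is possible because $R_1$ is the bounding rectangle of $R_1\cap R$ and $z$, which are at distance at most $2$.

These flips all lie in $R_1$ and the four corner $m\times m$ squares, which together have at most $40m^2$ sites. By (2), they can be forced in unit time with probability at least $e^{-Cm^2\log m}$. Meanwhile, every other site of $R$ either does not ring or keeps three plus neighbours.

By Lemma 3, $R^{(m)}\cup R_1^{(m)}$ then stays plus for time $n^3$ with probability $1-o(1)$. This set contains the cross of $R'$ through a central site of $R_1$. Lemma 4 proves (13).

*Step 5: the recursion.* Let $p_1$ be the probability that $S<\nu$ and $\sigma_{S+n^3}\supset R'$. Let $p_2=\mathbb P(S<\nu)-p_1$. By (12) with $j=m$ and by (13), we have $p_2\le1-\alpha/2$.

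The strong Markov property at $S'$ gives
$$\mathbb P_\sigma(Q)\le\varepsilon+p_1g'+p_2g(R).$$
If $g(R)>g'$, subtract $g'$ and take the supremum over $\sigma$. This gives
$$g(R)-g'\le\varepsilon+(1-\alpha/2)\big(g(R)-g'\big).$$
Hence $g(R)-g'\le2\varepsilon/\alpha\le n^{-2}$, proving (11). ∎

### 7.2 A thin region thickens

**Lemma 10.** For large $n$, if $0\in\sigma_0$, then $\mathbb P(Q^c)\ge e^{-k^3}$.

*Proof.* Call $z$ *thick* if at most $50k^2$ legal flips in $\Lambda_{3k}(z)$ can produce a plus $k\times k$ square in that box.

A connected plus set can fill its bounding rectangle by legal flips. So $z$ is thick if, now or after one legal flip in $\Lambda_{3k}(z)$, that box contains a connected plus set of width and height at least $k$.

Let $\tau$ be the minimum of $\zeta$, the first time $\Lambda_{n^2}$ contains a thick site, and the first time $B$ contains no plus. We first prove
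$$\mathbb P(\tau<\infty,\ \sigma_\tau\cap B\ne\varnothing)\ge\frac1{30n^2}.\tag{14}$$
We may assume $\tau>0$.

For a plus site $x$, let $C(x)$ be its component in $\sigma\cap\Lambda_k(x)$. Call $x$ *wide* if $C(x)$ has width at least $k$, and *tall* if it has height at least $k$. If $x$ is neither, then $C(x)$ is an entire plus component. Flipping a maximal run in its top row then takes fewer than $k$ legal flips and ends by lowering the energy.

Before $\tau$, the following statements hold within $\Lambda_{3n^2/4}$.

**(a)** Every plus site is wide or tall, but not both, and adjacent plus sites are of the same kind. Otherwise there would be a fragile or thick site.

**(b)** A legal flip to minus leaves every other wide site wide. Such a site cannot become tall, and if it became neither wide nor tall, it would have been fragile before the flip.

**(c)** A site that flips legally to plus next to a wide site becomes wide. Its component is too large for it to be neither. If it became tall, it would have been thick before the flip.

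**(d)** A facet containing a wide site has fewer than $k$ sites, all wide, and at most one convex end. No wide site is a neck. These statements follow from (a) and Lemma 7.

By symmetry of the axes, assume the origin is initially wide. Define
$$w(x)=e^{-\|x\|_\infty/n},\qquad F(\sigma)=\sum_{x\text{ wide}}w(x).$$
Then $F(\sigma_0)\ge1$ and $F\le10n^2$. Also $F<1/2$ whenever $B$ contains no plus.

Let $\mathcal I$ be the set of facets of wide sites that meet $\Lambda_{n^2/2}$. Write $w(I)$ for the largest weight on $I$.

Each $I\in\mathcal I$ has a concave end. This supplies a minus site that flips at rate $q$ and, by (c), increases $F$ by at least its weight. Distinct facets supply distinct sites, because a non-fragile site has at most one bend.

Flips to plus never decrease $F$. By (b) and (d), a flip in $\Lambda_{n^2/2}$ that decreases $F$ occurs at the unique convex end of some $I\in\mathcal I$. It has rate $1-q$ and costs at most $w(I)$. Flips outside $\Lambda_{n^2/2}$ contribute at least $-e^{-n/3}$ to $\mathcal LF$.

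The weights on and next to $I$ are $(1+o(1))w(I)$. Therefore, before $\tau$,
$$\mathcal LF\ge\Big(q-\frac12\Big)\sum_{I\in\mathcal I}w(I)-e^{-n/3}.$$

From a wide site in $\Lambda_{n^2/4}$, move right to the end of its run. This takes fewer than $n$ steps and reaches a facet in $\mathcal I$. Each facet is reached from at most $nk$ sites, so
$$F\le3nk\sum_{I\in\mathcal I}w(I)+e^{-n/5}.$$

For large $n$, these bounds give $\mathcal LF\ge n^{-2}(F-1/2)$ before $\tau$. Hence
$$e^{-(t\wedge\tau)/n^2}\big(F(\sigma_{t\wedge\tau})-\tfrac12\big)$$
is a bounded submartingale. At $t=n^3$, this yields
$$\tfrac12\le10n^2\Big(e^{-n}+\mathbb P(\tau\le n^3,\ \sigma_\tau\cap B\ne\varnothing)\Big),$$
which proves (14).

On the event in (14), either $\tau=\zeta$, so that $Q$ fails, or there is a thick site $z\in\Lambda_{n^2}$. In the latter case, force its square. By (2), this has probability at least $e^{-Ck^2\log k}$. During the forcing, $\Lambda_{3k+1}(z)$ always contains a plus, since otherwise the prescribed flips could not create one.

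Lemma 9 now gives
$$\mathbb P(Q^c)\ge\frac{e^{-Ck^2\log k}}{60n^2}\ge e^{-k^3}.\qquad∎$$

### 7.3 Fixation

**Proposition 11.** Under (8), minus wins.

*Proof.* For large $T$, take $n=\lceil(\log T)^2\rceil$, so that $k=O((\log\log T)^8)$. Let $G_T$ be the event that at least one of the following occurs:

1. $B$ contains a fragile site at some time in $[T,2T]$.
2. $B$ contains an $n$-run at some time in $[T,2T]$.
3. $B$ contains a plus at time $2T$.

By (3), (9) and the strong Markov property, the first event has probability at most $Cn^4e^{k^2}\mathcal E(T)$.

Once an $n$-run appears, it persists for time $1/n$ with probability at least $e^{-1}$. Integrating (8) over time bounds the probability of the second event by $Cn^5Te^{-an}$.

The third has probability at most $Cn^4\rho(2T)$. Proposition 8 therefore gives
$$\mathbb P(G_T)\le\exp\big(-\tfrac12(\log T)^{1/3}\big).$$

If the origin is plus at some time in $[T,2T]$, restart the process at the first such time. If the restarted process has no quiet exit, then $G_T$ occurs. By Lemma 10,
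$$\mathbb P(0\in\sigma_t\text{ for some }t\in[T,2T])\le e^{k^3}\mathbb P(G_T)\le\exp\big(-(\log T)^{1/4}\big)$$
for large $T$. This is summable along $T=2^i$. Borel–Cantelli and translation invariance finish the proof. ∎

## 8. Proof of Theorem 2

Fix $q\in(1/2,1)$. Let $U$ be the set of $p\in[0,1]$ for which $r_n(t)>e^{-an}$ for some $n$ and $t$. By Propositions 6 and 11, plus wins for $p\in U$ and minus wins for $p\notin U$.

Each $r_n(t)$ is nondecreasing in $p$ by monotonicity, and continuous in $p$ by finite speed. So $U$ is an increasing, relatively open subset of $[0,1]$.

At $p=1/2$, comparison with the symmetric process gives $\rho(t)\ge1/2$ for all $t$. Minus cannot win, so $1/2\in U$. By Theorem 1, $U$ misses a neighbourhood of $0$. Hence $U=(p_c(q),1]$ with $0<p_c(q)<1/2$. ∎
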